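\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{The spectral phase diagram of the Fibonacci quasicrystal in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z^d$ whose potential is a sum of $d$ Fibonacci sequences, one in each coordinate, and determine their almost sure spectral type for every $d$ and all coupling constants. The spectrum is purely absolutely continuous if the dimensions of the one-dimensional spectral measures add up to more than one, and purely singular continuous otherwise. We also find the thresholds for the absolute continuity of the density of states, which is the measure in Shubin's formula, and for the spectrum to have positive Lebesgue measure. The three thresholds are distinct.
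\end{abstract}
\maketitle

\section{Introduction and statement of results}

The subject of this paper is the spectral type of quasicrystal Hamiltonians in more than one dimension. In one dimension the standard models have singular continuous spectrum at every coupling. In higher dimensions one expects a transition from absolutely continuous to singular spectrum as the coupling grows (see \cite{DEG,DGS} and the numerical work cited there). We locate this transition for the square and cubic Fibonacci Hamiltonians and their analogues on $\Z^d$.

To be specific, let $\phi$ be the golden mean, $\alpha=1/\phi$ and $v_\omega(n)=\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)$. Given couplings $\lambda_1,\dots,\lambda_d>0$ and phases $\omega_1,\dots,\omega_d\in\R/\Z$, define $\mathbf H$ on $\ell^2(\Z^d)$ by
$$(\mathbf H\psi)(n)=\sum_{|m-n|=1}\psi(m)+\sum_{i=1}^d\lambda_i v_{\omega_i}(n_i)\,\psi(n).$$
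If $\Z^d$ is identified with the self-affine Delone set $\Lambda$ formed by the vertices of a product of $d$ Fibonacci tilings, then $\mathbf H$ is a $\Lambda$-equivariant operator of finite range in the sense of Schmieding and Trevi\~no \cite{ST}. Shubin's formula
\begin{equation}\label{eq:shubin}
\lim_{N\to\infty}N^{-d}\tr f(\mathbf H|_{[1,N]^d})=\int f\,d\boldsymbol\nu
\end{equation}
identifies the limiting distribution of eigenvalues with the \textbf{density of states} $\boldsymbol\nu$, the average over the phases of the spectral measure of $\delta_0$. The errors in (\ref{eq:shubin}) are described in \cite{ST} for polynomial $f$. Our goal is to determine the nature of the limit $\boldsymbol\nu$, and of the spectral measures of which it is the average.

The answer is in terms of the operator $H_{\lambda,\omega}$ obtained for $d=1$. Let $\Sigma_\lambda$ be its spectrum, $\nu_\lambda$ its density of states, and $\mu_{\lambda,\omega}$ the sum of the spectral measures of $\delta_0$ and $\delta_1$. The set $\Sigma_\lambda$ is a Cantor set of measure zero \cite{Su89}. Damanik, Gorodetski and Yessen \cite{DGY} proved that its box and Hausdorff dimensions have a common value $D_\Sigma(\lambda)<1$, and that $\nu_\lambda$ is exact dimensional, of dimension $D_\nu(\lambda)<D_\Sigma(\lambda)$. The spectral type is governed by a third number.

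\begin{theorem}\label{thm:dim}
For every $\lambda>0$ there is a number $D_\mu(\lambda)$ with $0<D_\mu(\lambda)<D_\nu(\lambda)$ such that, for almost every $\omega$ and $\mu_{\lambda,\omega}$-almost every $E$,
$$\lim_{\varepsilon\to0}\frac{\log\mu_{\lambda,\omega}([E-\varepsilon,E+\varepsilon])}{\log\varepsilon}=D_\mu(\lambda).$$
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\lambda_1,\dots,\lambda_d>0$. For almost every $(\omega_1,\dots,\omega_d)$ the spectrum of $\mathbf H$ is purely absolutely continuous if
$$D_\mu(\lambda_1)+\dots+D_\mu(\lambda_d)>1,$$
and purely singular continuous otherwise.
\end{theorem}

Thus the model with all couplings equal to $\lambda$ has absolutely continuous spectrum exactly when $d>1/D_\mu(\lambda)$. We show in \S\ref{sec:example} that $D_\mu(\lambda)$ tends to $1$ as $\lambda\to0$ and to $0$ as $\lambda\to\infty$, so both cases occur in every dimension $d\ge2$. The density of states and the spectrum have thresholds of their own.

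\begin{theorem}\label{thm:dos}
Let $d\ge1$ and $\lambda_1,\dots,\lambda_d>0$.
\begin{enumerate}
\item The measure $\boldsymbol\nu$ is absolutely continuous if $\sum_i D_\nu(\lambda_i)>1$, and singular otherwise.
\item The spectrum of $\mathbf H$ has positive Lebesgue measure if $\sum_i D_\Sigma(\lambda_i)>1$, and measure zero if $\sum_i D_\Sigma(\lambda_i)<1$.
\end{enumerate}
\end{theorem}

In particular there are couplings for which $\boldsymbol\nu$ has a density although the spectrum is purely singular continuous. We do not treat exceptional phases or the case $\sum_i D_\Sigma(\lambda_i)=1$. The proofs use the separable form of the potential and do not apply to models such as the Penrose tiling.

The closest earlier work concerns $d=2$. Damanik, Gorodetski and Solomyak \cite{DGS} proved that $\boldsymbol\nu$ is absolutely continuous for almost every pair of small couplings, and Damanik and Gorodetski \cite{DG18} obtained the thresholds of Theorem \ref{thm:dos} for almost every pair $(\lambda_1,\lambda_2)$. Their method averages over a coupling constant, so it does not give absolute continuity for any prescribed pair, nor on the diagonal $\lambda_1=\lambda_2$. Leclerc \cite{Lec} proved that the Fourier transform of $\nu_\lambda$ decays like a power when $\lambda$ is small. These results concern the density of states and the spectrum as a set, rather than the spectral measures.

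The measures in Theorems \ref{thm:main} and \ref{thm:dos} are convolutions, that is, projections of product measures. Marstrand's theorem gives the thresholds above for almost every direction of projection, but here the direction is prescribed. We show that small pieces of each factor are close to dilated copies of certain models, and that the dilation factors are spread out at a very fine resolution. The average over the pieces then replaces the average over directions. This idea goes back to Kaufman \cite{Kau} and Algom, Rodriguez Hertz and Wang \cite{ARW} for Fourier decay, and to Moreira and Yoccoz \cite{MY} and Hochman and Shmerkin \cite{HS} for sums of Cantor sets. The spreading is deduced from a temporal distance function, as in the work of Chernov \cite{Che} and Dolgopyat \cite{Dol}. That the Birkhoff coefficient of a period two orbit of the trace map supplies the necessary nonlinearity is due to Leclerc \cite{Lec}, who builds on \cite{TZ} and shows that it is nonzero for small $\lambda$. We show that it is nonzero for every $\lambda$.

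The paper is organized as follows. In \S\ref{sec:transfer} we estimate transfer matrices. In \S\ref{sec:trace} we recall the dynamics of the trace map and prove the spreading of dilation factors. In \S\ref{sec:spectral} we describe the spectral measures and prove Theorem \ref{thm:dim}. Theorems \ref{thm:main} and \ref{thm:dos} are proved in \S\ref{sec:conv}. In the last section we work out the phases of the square Fibonacci Hamiltonian.

\section{Transfer matrices}\label{sec:transfer}

We fix $\lambda>0$ and drop it from the notation. The constants $C,c>0$ and $\theta\in(0,1)$ may depend on $\lambda$ and may change from line to line. We write $f\asymp g$ if $cf\le g\le Cf$, for numbers and for quadratic forms.

Let $w_0=0$, $w_1=1$ and $w_{n+1}=w_nw_{n-1}$. The word $w_n$ has length $q_n\asymp\phi^n$, and for $n\ge1$ it is a prefix of $v_0(1)v_0(2)\cdots$. Each $v_\omega$ splits uniquely into \textbf{$n$-blocks}, which are copies of $w_n$ (long) or $w_{n-1}$ (short), and $(n+1)$-blocks are unions of $n$-blocks \cite{DL}. Let $b_n(\omega)$ be the type of the $n$-block containing the site $1$, and $\sigma_n(\omega)$ the sequence of the types of all $n$-blocks, indexed from that one.

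The sequence $(b_n)$ belongs to the shift $\mathcal B$ in which two consecutive terms are never both short. The word $b_n\cdots b_{n+j}$ records the type of the $(n+j)$-block and the place of the $n$-block in it, and each such word has probability $\asymp\phi^{-j}$. By translation invariance, the position of the site $1$ in its $n$-block is uniformly distributed given $\sigma_n(\omega)$.

The \textbf{state} at $k$ of a solution of $H_\omega\psi=z\psi$ is $\Psi_k=(\psi(k+1),\psi(k))^t$, and its \textbf{mass} on a block is the sum of $|\psi|^2$ over the block. Let $M_n(z)\in SL(2,\mathbb C)$ be the transfer matrix across $w_n$, so that $M_{n+1}=M_{n-1}M_n$. Put $x_n=\frac12\tr M_n$ and $p_n=(x_{n+1},x_n,x_{n-1})$. Then $p_0(z)=(\frac{z-\lambda}2,\frac z2,1)$ and $p_{n+1}=T(p_n)$, where $T(x,y,z)=(2xy-z,x,y)$ is the \textbf{trace map}. It preserves
$$\mathcal I(x,y,z)=x^2+y^2+z^2-2xyz-1,$$
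and $p_n$ takes values in the smooth surface $S=\{\mathcal I=\lambda^2/4\}$. By \cite{Su87}, $E\in\Sigma$ if and only if $(x_n(E))$ is bounded, and in that case
\begin{equation}\label{eq:suto}
|x_n|\le1+\lambda/2,\qquad\min(|x_n|,|x_{n+1}|)\le1\qquad\text{for all }n.
\end{equation}

Let $A_j(z)$ be the transfer matrix across $v_0(1)\cdots v_0(j)$ and, for real $E$, let $f_j$ be the first row of $A_{j-1}(E)$. The mass on $w_n$ is given by the quadratic form $Q_n=\sum_{j\le q_n}f_j^tf_j$ in the initial state. With $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, variation of constants gives
\begin{equation}\label{eq:var}
A_j(E)^{-1}A_j(z)=\big(1+(z-E)Jf_j^tf_j\big)\cdots\big(1+(z-E)Jf_1^tf_1\big).
\end{equation}
A \textbf{frame} is a real matrix $g$ with $|\det g|=1$. To work in the frame $g$ is to replace states $\Psi$ by $g\Psi$, and to transform matrices and forms accordingly.

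\begin{lemma}\label{lem:frame}
Let $E\in\Sigma$ and $n\ge1$, and define $s,t>0$ by $st=\lambda/2$ and $s^2-t^2=x_n^2+x_{n+1}^2-2$. There is a frame $g_n=g_n(E)\in SL(2,\R)$ in which the pair $(M_n-x_n,M_{n+1}-x_{n+1})$ is obtained by an orthogonal linear substitution from $tJ$ and a traceless symmetric matrix of norm $s$.
\end{lemma}

\begin{proof}
For the form $\frac12\tr(ab)$, the Gram matrix of the pair has diagonal entries $x_n^2-1$, $x_{n+1}^2-1$ and off-diagonal entry $x_{n+2}-x_nx_{n+1}$. Its determinant is $-\lambda^2/4$, so its eigenvalues are $-t^2$ and $s^2$. Diagonalizing it gives traceless matrices $a,b$ with $a^2=-t^2$, $b^2=s^2$ and $\tr(ab)=0$. Conjugate $\pm a$ to $tJ$. Then $\tr(Jb)=0$, so $b$ is symmetric.
\end{proof}

By (\ref{eq:suto}) we have $s,t\asymp1$. So in the frame $g_n$ the matrices $M_{n+i}$ are bounded for bounded $i$, the matrix $J$ is a combination of $1,M_n,M_{n+1}$ with coefficients $O(1/t)$, and $1,M_n,M_{n+1},M_nM_{n+1}$ is a basis of the matrix algebra with determinant $\pm\lambda^2$. It follows that any frame in which $M_n$ and $M_{n+1}$ are bounded differs from $g_n$ by a bounded matrix, since conjugation by that matrix is bounded on this basis. In particular $g_ng_{n+1}^{-1}$ is bounded.

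Put $m_n=\sqrt{\det Q_n}$ and $u_n=|p_n'(E)|$.

\begin{lemma}\label{lem:mass}
Let $E\in\Sigma$ and $n\ge8$. Then $m_n+m_{n-1}\le m_{n+1}\le Cm_n$ and $u_n\asymp m_n$. In the frame $g_n$ the forms $Q_{n-1},Q_n,Q_{n+1}$ are comparable to $m_n$ times the identity, and
\begin{equation}\label{eq:gron}
A_j(z)=A_j(E)\big(1+O(u_n|z-E|)\big)\qquad\text{for }j\le q_{n+1},\ |z-E|\le2/u_n.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is Minkowski's determinant inequality for $Q_{n+1}=Q_n+M_n^tQ_{n-1}M_n$.

For $n\ge2$, the word $w_{n+3}=w_nw_{n-1}w_nw_nw_{n-1}$ contains three long $n$-blocks. The states at their left ends are $M_{n+1}^{-1}\Psi$, $\Psi$ and $M_n\Psi$ for some $\Psi$. Since $M_{n+1}^{-1}=2x_{n+1}-M_{n+1}$, in the frame $g_n$ the vector $J\Psi$ is a combination of these three with coefficients $O(1/t)$. Hence every positive semidefinite form $Q$ satisfies
\begin{equation}\label{eq:three}
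Q(M_{n+1}^{-1}\Psi)+Q(\Psi)+Q(M_n\Psi)\ge ct^2\|Q\||\Psi|^2.
\end{equation}
Taking $Q=Q_n$ and using $Q_{n-1}\le Q_n$, we get $Q_{n+3}\asymp\|Q_n\|\cdot1$. As the $Q_n$ increase and consecutive frames are comparable, this gives the assertions on $Q_n$ and $m_n$.

Now (\ref{eq:var}) gives (\ref{eq:gron}) with $m_n$ in place of $u_n$, on any disc of radius $O(1/m_n)$, and so $u_n\le Cm_n$. For the converse choose $j\in\{n,n+1\}$ with $|x_j|\le1$. The matrix $(M_j-x_j)J$ is symmetric with determinant $1-x_j^2\ge0$, so it is semidefinite, and its norm is at least $c$ by Lemma \ref{lem:frame}. By (\ref{eq:var}), $2|x_j'|=|\tr((M_j-x_j)JQ_j)|\ge cm_n$.
\end{proof}

We fix a small constant $r>0$. On $|\zeta|\le r$ the curve $\zeta\mapsto p_n(E+\zeta/u_n)$ is then uniformly bi-Lipschitz, and the error in (\ref{eq:gron}) is small.

\section{The trace map}\label{sec:trace}

The real points of $S$ with bounded two-sided orbit form a locally maximal hyperbolic Cantor set $\Omega$, on which $T$ is conjugate to a mixing subshift of finite type of entropy $\log\phi$ \cite{Cas,DG09,Can}. We have $E\in\Sigma$ if and only if $p_0(E)\in W^s(\Omega)$, and the line $p_0(\R)$ is transverse to the stable manifolds for every $\lambda>0$ \cite{DGY}. Since $\det DT=-1$, the map $T$ preserves an area form on $S$ up to sign.

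Choose a Markov partition of $\Omega$ into small disjoint rectangles. For $E\in\Sigma$ and $n$ at least some $n_0\ge10$, the point $p_n(E)$ lies on a local stable manifold of one rectangle, whose symbol we call $a_n(E)$. We use the following standard consequences of transversality, the inclination lemma and bounded distortion (see \cite{PT}, and \cite{MY} for the limit geometries in (H3)).

\begin{enumerate}
\item[(H1)] There is a mixing one-sided subshift of finite type $\mathcal A$, of entropy $\log\phi$, and a partition of $\Sigma$ into finitely many clopen \textbf{pieces}, each mapped bijectively by $E\mapsto(a_n(E))_{n\ge n_0}$ onto the sequences of $\mathcal A$ with a given first symbol. Fixing the piece and the symbols up to time $n$ defines a \textbf{cylinder} of level $n$. These cylinders form a partition $\mathcal P_n$.
\item[(H2)] If $E,E'\in I\in\mathcal P_n$, then $u_n(E)\asymp u_n(E')$, $\operatorname{diam}I\le r/(4u_n)$ and $\operatorname{dist}(I,\Sigma\setminus I)\ge c/u_n$. Points of $S$ with different symbols are at least $c$ apart.
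\item[(H3)] If $a_{n+i}(E)=a_{n'+i}(E')$ for $|i|\le k$, then for one choice of sign
$$\big|p_n(E+\zeta/u_n(E))-p_{n'}(E'\pm\zeta/u_{n'}(E'))\big|\le C\theta^k\qquad(\zeta\in\mathbb C,\ |\zeta|\le1).$$
\item[(H4)] If $a_{n+i}(E)=a_{n'+i}(E')$ for all $i\ge0$, then $p_n(E)$ and $p_{n'}(E')$ lie on one local stable manifold, which is uniformly transverse to both curves. In $i$ steps their distance is multiplied by a factor $\asymp u_n/u_{n+i}$. If the two points and the two tangent lines differ by at most $s$, then $\log(u_{n+i}/u_n)(E)$ and $\log(u_{n'+i}/u_{n'})(E')$ differ by $O(s)$.
\end{enumerate}

The rate in (H4) comes from the preservation of area. In (H3), for small real $\zeta$, the two arcs are $O(\theta^k)$-close in $C^1$ during the last $k/2$ steps, and the distortion accumulated earlier is $O(\theta^k)$. The estimate extends to complex $\zeta$ by the two-constants theorem, since both curves are bounded on $|\zeta|\le2$.

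By (H2) and (H3), $\log(u_{n+1}/u_n)$ changes by $O(\theta^k)$ when symbols at distance more than $k$ from time $n$ are changed. So $u_{n+j}/u_n$ depends, up to a bounded factor, only on the word $\ba=a_n\cdots a_{n+j}$. We call it $K(\ba)$. It lies between $c\phi^j$ and $C^j$.

\subsection{Nonlinearity}
Define $\beta>4$ by $(\beta-4)(\beta+1)=\lambda^2$, and $\gamma_0,\gamma_1>0$ by $\gamma_0+\gamma_1=\gamma_0\gamma_1=\beta$. Then $\frac12(\gamma_1,\gamma_0,\gamma_1)\in S$ is a fixed point of $T^2$, and its two multipliers on $S$ have product $1$ and sum $2\beta-1$. By Moser's theorem on analytic area-preserving maps \cite{Mos}, there are analytic coordinates near it in which
$$T^2(y_1,y_2)=\big(y_1\Theta(y_1y_2),\,y_2/\Theta(y_1y_2)\big),\qquad\Theta(0)>1.$$

\begin{lemma}\label{lem:birk}
For every $\lambda>0$ we have $\Theta'(0)\ne0$.
\end{lemma}

\begin{proof}
Consider the nearby orbit on $S$ with $x_1=x_{-1}=\gamma_1/2+\varepsilon$. The recursion $x_{n+1}+x_{n-2}=2x_nx_{n-1}$ is reversible, so $x_{-n}=x_n$. Let $\varrho>1$ satisfy $\varrho^2=\Theta(y_1y_2)$ on this orbit, and put $\kappa=\varrho+1/\varrho$. At $\varepsilon=0$ we have $\kappa^2=2\beta+1$. By the normal form,
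$$x_n=\sum_{j\in\Z}X_j\varrho^{jn}\quad(n\text{ even}),\qquad x_n=\sum_{j\in\Z}Y_j\varrho^{jn}\quad(n\text{ odd}),$$
where $X_j,Y_j=O(\varepsilon^{|j|})$ and $(2X_0,2Y_0)=(\gamma_0,\gamma_1)+O(\varepsilon^2)$. This holds on any bounded range of $n$ as $\varepsilon\to0$, so we may compare coefficients of $\varrho^{jn}$. We get $X_{-j}=X_j$, $Y_{-j}=Y_j$ and
$$Y_j\varrho^j+X_j\varrho^{-2j}=2\sum_iX_iY_{j-i}\varrho^{i-j}.$$
Up to $O(\varepsilon^5)$, the equations $j=\pm1$ are
$$Y_1\big((1-2X_2)\varrho^{\pm1}-2X_0\varrho^{\mp1}\big)=X_1\big(2Y_0-(1-2Y_2)\varrho^{\mp2}\big).$$
Their difference gives $(1+\gamma_0)Y_1=\kappa X_1+O(\varepsilon^3)$. Also $\kappa Y_1=\varepsilon+O(\varepsilon^2)$, so $\Pi:=X_1Y_1\asymp\varepsilon^2$.

From now on we compute modulo $O(\varepsilon^4)$. The two equations give
\begin{equation}\label{eq:kappa}
X_1^2+Y_1^2=\frac{(\beta+2)\Pi}{\kappa},\qquad\kappa^2=\Big(1+\frac{2X_0}{1-2X_2}\Big)\Big(1+\frac{2Y_0}{1-2Y_2}\Big).
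\end{equation}
Write $4X_0Y_0=\beta+\eta$. The equations $j=0$ and $j=\pm2$ give
$$2X_0+2Y_0=\beta+\eta+4\kappa\Pi,\qquad(X_2,Y_2)=\frac{\Pi}{\kappa\beta(2\beta-3)}\,(2\beta+\gamma_0,\,2\beta+\gamma_1).$$
The invariant can be written as $\mathcal I+1=x_n^2+x_{n-1}^2-x_{n+1}x_{n-2}$. Its constant term is
$$X_0^2+Y_0^2-X_0Y_0+2(X_1^2+Y_1^2)-(\kappa^3-3\kappa)\Pi=(\beta^2-3\beta)/4,$$
whence $(2\beta-3)\eta=-24(\beta+1)\Pi/\kappa$. Substituting in (\ref{eq:kappa}),
$$\kappa^2-(2\beta+1)=2\eta+4\kappa\Pi+\frac{4(4\beta-1)\Pi}{\kappa(2\beta-3)}=\frac{16\lambda^2\,\Pi}{\kappa(2\beta-3)}.$$
So $\Theta(y_1y_2)-\Theta(0)$ is of exact order $\varepsilon^2$. Since $y_1y_2=O(\varepsilon^2)$, this proves the lemma.
\end{proof}

Fix a symbol $o$ and two different admissible words $\be_0,\be_1$ of equal length which begin and end with $o$. Consider four energies $E_{ij}$ in one piece with codes $\mathbf p\,\be_i\,\ba'\,\be_j\,\mathbf f$, where $i,j\in\{0,1\}$. For a time $n$ after the end of $\be_j$, put
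$$\Delta=\sum_{i,j}(-1)^{i+j}\log u_n(E_{ij}).$$

\begin{lemma}\label{lem:four}
Suppose that $\mathbf p\,\be_0\,\ba$ is the beginning of a code, with $\ba$ nonempty. Then $\ba$ has an extension $\ba'$ by at most $C$ symbols, which can be followed by $o$, such that for all $\mathbf f$ and $n$
$$c/K(\ba)\le|\Delta|\le C|\ba|/K(\ba).$$
\end{lemma}

\begin{proof}
Continue $\mathbf p\,\be_i\,\ba$ by a word of bounded length, and then forever by the code of the period two orbit. Call the resulting energies $E_0,E_1$. Let $l_0$ be the time at which $\be_i$ ends, and write $u_l=u_l(E_0)\asymp u_l(E_1)$ and $s_l=u_{l_0}/u_l$. By (H2) and (H4), $|p_l(E_0)-p_l(E_1)|\asymp s_l$ for $l\ge l_0$. At some time $l_1$, a large but bounded number of steps after the end of $\ba$, both points lie on the axis $y_1=0$, well inside Moser's chart.

Let $\pi_l=y_1$ for $l=l_1,l_1+2,\dots$, and for other $l$ let $\pi_l$ be the linear coordinate in the direction of $p_l'(E_0)$. The discs $U_l=\{|z-E_0|\le c/m_l(E_0)\}$ are nested. By (H3), for $l\ge l_0+C$ the equation $\pi_l(p_l(h_l(z)))=\pi_l(p_l(z))$ defines a holomorphic map $h_l$ from $U_l$ to a neighborhood of $E_1$. It satisfies $|h_l'|\asymp1$, and $\delta_l:=p_l\circ h_l-p_l$ is $O(\theta^{l-l_0})$. On $U_{l+1}$ we have, pointwise, $h_{l+1}-h_l=O(|\delta_l|/u_l)$, and therefore
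$$\delta_{l+1}\in DT(p_l)\delta_l+\mathbb Cp_{l+1}'+O(\theta^{l-l_0}|\delta_l|).$$
The vector $\delta_l$ is tangent to $S$ up to $O(|\delta_l|^2)$, and $|v\times v'|/|\nabla\mathcal I|$ is invariant under $DT$ for complex tangent vectors $v,v'$. So $|p_l'\times\delta_l|/|\nabla\mathcal I(p_l)|$, which is comparable to $u_l|\delta_l|$, changes at each step by a factor $1+O(\theta^{l-l_0})$. Hence $|\delta_l|\le Cs_l$ on $U_l$. Summing the Cauchy estimates for the differences $h_{l+1}-h_l$, we obtain on $\frac12U_l$
\begin{equation}\label{eq:hder}
|h_l''|\le C(l-l_0)u_{l_0},\qquad|h_l'''|\le Cu_{l_0}u_l.
\end{equation}

Take $l=l_1+2k$. Let $\ba'$ follow the code of $E_0$ until time $l+C$ and then lead to $o$ in a bounded number of steps. Then $E_{00},E_{01}\in\frac12U_l$ and $|E_{00}-E_{01}|\asymp1/u_l$. By (H4), $p_l(E_{1j})=p_l(E_{0j})+O(s_l)$. So $E_{1j}=h_l(E_{0j})+O(s_l/u_l)$, and since $|\delta_l'|\le Cs_lu_l$ the tangent lines at these two points differ by $O(s_l)$. The last part of (H4) and (\ref{eq:hder}) now give
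\begin{equation}\label{eq:delta}
\Delta=\log\frac{h_l'(E_{00})}{h_l'(E_{01})}+O(s_l)=(E_{00}-E_{01})\Big(\frac{h_l''}{h_l'}(E_0)+O(u_{l_0})\Big),
\end{equation}
with constants independent of $k$.

Let $(y_1(z),y_2(z))$ be the coordinates of $p_{l_1}(z)$. The map $h_l$ sends $E_0$ to $E_1$ and preserves the function $y_1\Theta(y_1y_2)^k$. Differentiating twice at $E_0$, where $y_1=0$, gives
$$\frac{h_l''}{h_l'}(E_0)=\frac{h_{l_1}''}{h_{l_1}'}(E_0)+2k\,\frac{\Theta'(0)}{\Theta(0)}\,y_1'(E_0)\big(y_2(E_0)-y_2(E_1)\big).$$
By Lemma \ref{lem:birk} the coefficient of $k$ has modulus $\asymp u_{l_1}s_{l_1}=u_{l_0}$. So if $k_1$ is a large constant, the last factor in (\ref{eq:delta}) has modulus at least $u_{l_0}$ for $k=0$ or for $k=k_1$. For that $k$ we have $cs_l\le|\Delta|\le C(l-l_0)s_l$ and $s_l\asymp1/K(\ba)$.
\end{proof}

\subsection{The distribution of scales}
Fix an admissible infinite continuation of each symbol. The \textbf{center} $E_I$ of $I\in\mathcal P_n$ is the point of $I$ whose code continues in this way after time $n$. We put $u_I=u_n(E_I)$. A Markov measure on $\mathcal A$ defines, through the coding, a measure on each piece.

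\begin{proposition}\label{prop:spread}
Choose $I\in\mathcal P_n$ according to a fully supported Markov measure, conditioned on the piece and on the symbols from time $n/2$ on. If $1\le R\le\exp(\log^3n)$, then $\log u_I$ lies in any given interval of length $1/R$ with probability at most $Cn/R$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. By Esseen's inequality the probability is at most $CR^{-1}\int_{-R}^R|\EE e^{i\xi\log u_I}|\,d\xi$. So it suffices to bound the integrand by $1/R$ when $n\le|\xi|\le R$.

Let $L=\lfloor n^{1/4}\rfloor$. In a window of $3L$ consecutive times mark two \emph{slots} of length $|\be_0|$, starting at positions $L$ and $L+j$, where $j\le L/2$. If both slots begin and end with $o$, we can fill them with $\be_0,\be_1$ and form $\Delta$. Up to $O(n\theta^L)$, it does not depend on the symbols outside the window. Call the window \emph{active} if $n^{-1/10}\le|\xi\Delta|\le1$ whatever those symbols are. This property does not depend on the interiors of the slots.

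For some $j$, a stationary window is active with probability at least $c/\log^3n$. Indeed, the first slot begins and ends with $o$ with probability at least $c$. Let $\ba$ be the shortest word following it with $K(\ba)\ge|\xi|n^{1/20}$; its length is at most $C\log^3n$. With conditional probability at least $c$, it is continued by the extension of Lemma \ref{lem:four} (for some fixed choice of the symbols before the window) and then by $\be_0$. The window is then active for the corresponding $j$, and there are at most $C\log^3n$ possible values of $j$.

Fix such a $j$ and place $\asymp n^{3/4}$ windows in $[n/4,n/2-L]$, at distance $L$ from each other. By the Markov property and mixing, each is active with probability at least $c/\log^3n$ given the others. So outside an event of probability $e^{-\sqrt n}$, at least $\sqrt n$ of them are active.

Now condition on everything except the interiors of the slots of the active windows. The slots are then independent, and each takes each of the values $\be_0,\be_1$ with probability at least $c$. Up to $O(n\theta^L)$, $\log u_I$ is a sum of functions of single windows. The characteristic function at $\xi$ of each summand coming from an active window has modulus at most $1-cn^{-1/5}$. Therefore
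$$|\EE e^{i\xi\log u_I}|\le e^{-\sqrt n}+e^{-cn^{3/10}}+C|\xi|n\theta^L\le1/R.\qedhere$$
\end{proof}

\section{Spectral measures and their dimension}\label{sec:spectral}

Let $E\in\Sigma$, and consider the $n$-block and the $(n+j)$-block containing a given site. Let $W_{n,j}$ be the maximum, over real solutions at energy $E$, of the mass on the first divided by the mass on the second. Let $X_{n,j}$ be the transfer matrix from the left end of the second, in the frame $g_{n+j}$, to the left end of the first, in the frame $g_n$. Thus $X_{n,j}=X_{n,1}\cdots X_{n+j-1,1}$, where $X_{l,1}$ is $g_lg_{l+1}^{-1}$ or $g_lM_lg_{l+1}^{-1}$ and is bounded. By Lemma \ref{lem:mass},
\begin{equation}\label{eq:W}
W_{n,j}\asymp\|X_{n,j}\|^2\,\frac{u_n}{u_{n+j}}\qquad\text{and}\qquad W_{n,j}\le C\theta^j.
\end{equation}
For the second estimate, note that an $(n+2)$-block consists of two or three $n$-blocks of comparable masses, so that $W_{n,2}\le1-c$, and that $W$ is submultiplicative.

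\subsection{Green's functions}
Let $\boldsymbol\mu_k$ be the $2\times2$ matrix spectral measure of the pair $(\delta_{k+1},\delta_k)$. Then $\mu_\omega=\tr\boldsymbol\mu_0$, and $d\boldsymbol\mu_{k'}=A\,d\boldsymbol\mu_k\,A^t$ if $A(E)$ is the transfer matrix from $k$ to $k'$. For $\im z>0$ let $\Psi^\pm$ be the states at $k$ of the solutions decaying at $\pm\infty$. Up to a real constant matrix, the Borel transform of $\boldsymbol\mu_k$ is
\begin{equation}\label{eq:G}
G_k(z)=\frac{\Psi^+(\Psi^-)^t+\Psi^-(\Psi^+)^t}{2\det(\Psi^+,\Psi^-)}.
\end{equation}
Applying $F\in SL(2,\mathbb C)$ to both states replaces $G_k$ by $FG_kF^t$.

The \emph{flux} $\im(\psi(k+1)\overline{\psi(k)})$ of a state is invariant under $SL(2,\R)$, and its sign divides the complex projective line into an upper and a lower hemisphere. Along a solution it increases by $\im z\,|\psi(k)|^2$ at the site $k$. So $\Psi^-$ is in the upper hemisphere and $\Psi^+$ in the lower one. For any such pair of directions, the imaginary part of (\ref{eq:G}) is positive definite.

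Let $z=E+\zeta/u_n$ with $|\zeta|\le r$ and $\tau=\im\zeta>0$, and work in the frame $g_n$. By Lemma \ref{lem:mass}, the flux increases across an $n$-block by at least $c\tau|\Psi|^2$. Hence:
\begin{enumerate}
\item[($*$)] $M_n(z)$ and $M_{n-1}(z)$ map the upper hemisphere into its part at distance at least $c\tau$ from the equator. Their inverses do the same for the lower hemisphere.
\end{enumerate}

The next estimate is in the spirit of the inequality of Jitomirskaya and Last \cite{JL}.

\begin{proposition}\label{prop:ball}
Let $k\in\Z$, $g\in SL(2,\R)$ and $E\in\Sigma$. Put $Y_n=gAg_n^{-1}$, where $A$ is the transfer matrix at energy $E$ from the left end of the $n$-block containing $k+1$ to $k$. For each fixed $\rho>0$, the measure $\tr(g\boldsymbol\mu_kg^t)$ gives mass $\asymp\|Y_n\|^2/u_n$ to the interval of radius $\rho/u_n$ around $E$. The same holds for the cylinder of level $n$ containing $E$.
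\end{proposition}

\begin{proof}
Take $z=E+ir/u_n$. Apply ($*$) to $\Psi^-$ at the left end of the block and to $\Psi^+$ at the right end. By (\ref{eq:gron}) and the monotonicity of the flux, the states $Y_n^{-1}g\Psi^\pm$ at $k$ are at distance at least $c$ from the equator. So $g(\im G_k)g^t\asymp Y_nY_n^t$, and the Poisson integral $P_n$ of our measure at $z$ satisfies $P_n\asymp\|Y_n\|^2$. This gives the upper bound.

Since $Y_{n+j}=Y_nX_{n,j}$, the estimates (\ref{eq:W}) give
$$P_{n+j}\ge cP_n\|X_{n,j}\|^{-2}\ge c\,\theta^{-j}P_n\,u_n/u_{n+j}.$$
Comparing Poisson kernels, the complement of the interval contributes at most $C_\rho P_nu_n/u_{n+j}$ to $P_{n+j}$. So for a large $j$ depending only on $\rho$, the interval contributes at least half of $P_{n+j}$. This gives the lower bound. The assertion on cylinders follows from (H2).
\end{proof}

The sum of $\|Y_n\|^2$ over the positions in an $n$-block, with $g=1$, is comparable to $\|Q_n\|\asymp u_n$. Therefore
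\begin{equation}\label{eq:mean}
\EE\big(\mu_\omega(I)\mid\sigma_n(\omega)\big)\asymp\phi^{-n}\quad\text{and}\quad\nu(I)\asymp\phi^{-n}\qquad(I\in\mathcal P_n).
\end{equation}

\subsection{Weights}
We recall a classical fact (see \cite{Gol}). On pairs $(A,B)$ in $SL(2)$ whose commutator has trace different from $2$, the map $(\tr A,\tr B,\tr AB)$ is a submersion whose fibers are the conjugacy classes. Real pairs in one fiber are conjugate by a frame. Our pairs $(M_{n-1},M_n)$ have commutator of trace $2+\lambda^2$, and in the frames $g_n$ they range over a compact set.

\begin{lemma}\label{lem:weights}
Up to a bounded factor, $W_{n,j}$ depends only on the word $\bu=(\ba,\bb)=(a_l,b_l)_{n\le l\le n+j}$ of $\mathcal A\times\mathcal B$. The resulting weights $W(\bu)$ have the following properties.
\begin{enumerate}
\item $\sum_{\bb}W(\ba,\bb)\asymp1$ for every $\ba$.
\item $c^{|\bv|}W(\bu)\le W(\bu\bv)\le CW(\bu)W(\bv)$ whenever $\bu\bv$ is admissible.
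\item For all $\bu,\bv$ there is a word $\mathbf c$ of fixed length with $W(\bu\mathbf c\bv)\ge cW(\bu)W(\bv)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:gron}), moving $E$ within its cylinder of level $n+j$ changes $\|X_{n,j}\|$ by a bounded factor. So it suffices to compare two sequences of matrices, $M$ and $\tilde M$, whose traces lie on one local stable manifold. We index both from time $n$. By (H4) their traces at time $n+i$ differ by $O(s_i)$, where $s_i=u_n/u_{n+i}$.

Choose the frames $\tilde g_{n+i}$ so that the two pairs at time $n+i$, each in its frame, differ by $O(s_i)$. This changes norms only by bounded factors. The quotient of the two changes of frame from one time to the next then commutes, up to $O(s_i)$, with a basis of the matrix algebra, so it is $\pm1+O(s_i)$. Thus $\tilde X_{n+i,1}=\pm X_{n+i,1}+O(s_i)$, and
$$\tilde X_{n,i+1}X_{n,i+1}^{-1}=\pm\tilde X_{n,i}X_{n,i}^{-1}\big(1+O(s_i\|X_{n,i}\|^2)\big).$$
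By (\ref{eq:W}) the errors are $O(\theta^i)$. So $\|\tilde X_{n,j}\|\asymp\|X_{n,j}\|$, which proves the first assertion.

Property (1) holds because the masses of the sub-blocks add up to the mass of the block and the space of solutions has dimension two. Property (2) follows from (\ref{eq:W}).

For (3), fix a connecting word in $\mathcal A$, and write the matrix of $\bu\mathbf c\bv$ as $X_\bu X_{\mathbf c}X_\bv$. Its norm is at least $\|X_\bu\|\|X_\bv\||f(X_{\mathbf c}\Psi)|$, for a unit covector $f$ and a unit vector $\Psi$ independent of the $\mathcal B$-part of $\mathbf c$. As that part varies, $X_{\mathbf c}\Psi$ runs over the states at the left ends of all $l$-blocks of a given type in a block several levels higher, where $l$ is the last time of $\bu$. If the type is long, (\ref{eq:three}) with $Q=f^2$ shows that $|f|\ge c$ on one of them. Short $l$-blocks are the second parts of long $(l+1)$-blocks, so that case follows from (\ref{eq:three}) at level $l+1$.
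\end{proof}

A theorem of Feng \cite[Theorem 5.5]{Fen} states that positive weights on the words of a subshift which satisfy the upper bound in (2), and (3), admit an ergodic invariant probability measure $\PP$ with $\PP[\bu]\asymp W(\bu)/\sum_{|\bv|=|\bu|}W(\bv)$. By (1), in our case
\begin{equation}\label{eq:gibbs}
\PP[\bu]\asymp\phi^{-|\bu|}W(\bu),\qquad\text{and hence}\qquad\PP[\bu\bv]\le C\,\PP[\bu]\,\PP[\bv].
\end{equation}
Let $W_j$ and $K_j$ be the values of $W$ and $K$ on the first $j$ symbols of a sequence. By Kingman's theorem there are constants $h,\chi$ such that, $\PP$-almost surely,
$$-\tfrac1j\log W_j\to h,\qquad\tfrac1j\log K_j\to\chi.$$
By (\ref{eq:W}), $h>0$. We define $D_\mu=h/\chi$. The marginal of $\PP$ on $\mathcal A$ gives mass $\asymp\phi^{-j}$ to words of length $j$, so by (\ref{eq:mean}) we have $D_\nu=\log\phi/\chi$.

\begin{proof}[Proof of Theorem \ref{thm:dim}]
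Let $\bu$ be the word of $(E,\omega)$ from time $n_0$ to time $n$. By Proposition \ref{prop:ball}, $\mu_\omega$ gives mass $\asymp W(\bu)$ to the cylinder of level $n$ containing $E$, and also to the interval of radius $1/u_n$ around $E$. So on each piece, the law of the code of $(E,\omega)$ under $d\omega\,\mu_\omega(dE)$ is at most $C\PP$. The local dimension is therefore $h/\chi$ almost everywhere.

It remains to show that $h<\log\phi$. By (\ref{eq:gibbs}) the entropy of $\PP$ is $\log\phi+h$. So $h\le\log\phi$, and equality forces $\PP$ to be the measure of maximal entropy of $\mathcal A\times\mathcal B$. In that case $W(\bu)\asymp\phi^{-|\bu|}$ for every $\bu$.

We rule this out with the period six orbit of $(0,0,a)$, where $a^2=1+\lambda^2/4$ (compare \cite{KST}). If $\tilde M_0=A$ and $\tilde M_1=B$ are traceless, then $A^2=B^2=-1$ and the recursion gives the periodic sequence $A,B,AB,BAB,B,-BA,A,B,\dots$. One frame serves for all times. If all $b_l$ are long, the blocks share their left end, so $\tilde X_{n,j}=1$. By the proof of Lemma \ref{lem:weights}, $W_j\asymp1/K_j$ along the corresponding code. In the first two coordinates, the derivative of $T^6$ at $(0,0,a)$ is the square of $\left(\begin{smallmatrix}4a^2-1&2a\\2a&1\end{smallmatrix}\right)$. This matrix has the eigenvalue $2a^2+\sqrt{4a^4+1}>2+\sqrt5=\phi^3$. Hence $\phi^jW_j\to0$ along this code.
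\end{proof}

\begin{lemma}\label{lem:ld}
If $s<D_\mu$ and $c_0>0$, then $\PP(W_jK_j^s\ge c_0)$ decays exponentially in $j$.
\end{lemma}

\begin{proof}
For $0<t\le1$ let $Z_j(t)=\EE(W_jK_j^s)^t$. By (\ref{eq:gibbs}), $Z_{j+j'}\le C_0Z_jZ_{j'}$, with $C_0$ independent of $t$. By bounded convergence, $Z_j(A/j)\to e^{-A(h-s\chi)}$ for each $A>0$. So $C_0Z_j(t)<1$ for some $j$ and $t$. For this $t$ the sequence $Z_j(t)$ decays exponentially, and Markov's inequality applies.
\end{proof}

The same proof applies to a fully supported Markov measure $\PP$ on $\mathcal A$, with $W(\ba)=\PP[\ba]$ and with $D_\mu$ replaced by the \emph{dimension} of $\PP$, that is, its entropy divided by its Lyapunov exponent.

\section{Convolutions and absolute continuity}\label{sec:conv}

Throughout this section $N$ is a large integer and $R=\exp(\log^2N)$. Every positive power of $R$ eventually exceeds every power of $N$. We write $\|\cdot\|$ for the total variation of a measure.

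\begin{definition}
A random measure $\mu$ on $\R$, of mass at most $C$, is \textbf{locally Salem of exponent $s$} if for every large $N$ it can be written as $\mu=\sum_Ic_I\rho_I+\eta$, where $c_I\ge0$, $\sum c_I\le C$ and $\EE\|\eta\|\le CN^{-2}$, each $\rho_I$ is a signed measure with $\|\rho_I\|\le C$ supported in an interval of length $CR2^{-N}$, and
$$\EE\sum_Ic_I|\hat\rho_I(\xi)|^2\le CR^{-s}\qquad\text{for all }2^{N-1}\le|\xi|\le2^{N+1}.$$
\end{definition}

\begin{proposition}\label{prop:crit}
If $\mu_1,\dots,\mu_d$ are independent and locally Salem of exponents $s_1,\dots,s_d$ with $\sum s_i>1$, then $\mu_1*\dots*\mu_d$ is almost surely absolutely continuous.
\end{proposition}

\begin{proof}
Let $\psi_N(x)=2^N\psi(2^Nx)$ be a Littlewood--Paley decomposition, with $\psi$ a Schwartz function and $\hat\psi$ supported in $\frac12\le|\xi|\le2$. The measure $\rho=\rho_{I_1}*\dots*\rho_{I_d}$ is supported in an interval of length $CR2^{-N}$, so
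$$\|\psi_N*\rho\|_{L^1}\le C(R2^{-N})^{1/2}\|\psi_N*\rho\|_{L^2}+C/R.$$
Multiply by $c_{I_1}\cdots c_{I_d}$, sum, and take expectations. By the Cauchy--Schwarz inequality, Plancherel's theorem and independence,
$$\EE\|\psi_N*\mu_1*\dots*\mu_d\|_{L^1}\le CR^{(1-\sum s_i)/2}+CN^{-2}.$$
This is summable in $N$, so the Littlewood--Paley series almost surely converges in $L^1$.
\end{proof}

We now describe the small pieces of $\mu_\omega$. For $I\in\mathcal P_n$, let $\boldsymbol\mu$ be the matrix spectral measure at the left end of the $n$-block containing the site $1$, and let $g_n=g_n(E_I)$. Let $\fm_I$ be the restriction to $I$ of $u_Ig_n\boldsymbol\mu g_n^t$, written in the variable $x=u_I(E-E_I)$. It is supported in $[-r/4,r/4]$ and depends on $\omega$ only through $\sigma_n(\omega)$. By Proposition \ref{prop:ball}, the sub-cylinder $I'$ with symbols $\ba$ at the times $n,\dots,n+j$ satisfies
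\begin{equation}\label{eq:sub}
\tr\fm_I(I')\asymp W(\ba,b_n\cdots b_{n+j}).
\end{equation}

At $E_I$, the pair $(M_{n-1},M_n)$ in the frame $g_n$ and the unit vector $p_n'/u_n$ range over a compact set. Divide that set into finitely many small cells. The \textbf{$k$-type} of $I$ consists of its level, its last $k$ symbols and its cell.

\begin{lemma}\label{lem:model}
If $I$ and $\tilde I$ have the same $k$-type, then
$$\frac1{\mu_\omega(I)}\int_Ie^{-i\xi(E-E_I)}\,d\mu_\omega(E)=\int e^{-i\xi x/u_I}\tr\big(Z(x)\,d\fm_{\tilde I}(x)\big)+O\big((1+|\xi|/u_I)\theta^k\big).$$
Here $Z$ is a matrix function, holomorphic and bounded by $C$ on $|x|<r$ and real for real $x$, and $\mu_\omega(I)Z$ depends on $\omega$ only through the position of the site $1$ in its $n$-block.
\end{lemma}

\begin{proof}
Let $\mathcal M(\zeta)$ be the pair $(M_{n-1},M_n)$ at $E_I+\zeta/u_I$, and $G(\zeta)$ the function (\ref{eq:G}) at the left end of the block, both in the frame $g_n$. Define $\tilde{\mathcal M}$ and $\tilde G$ from $\tilde I$ in the same way. By (H3) the traces of $\mathcal M(\zeta)$ and $\tilde{\mathcal M}(\zeta)$ differ by at most $\varepsilon=C\theta^k$; the sign in (H3) is $+$ because the cells agree. Near a cell, the traces and a conjugating matrix are holomorphic coordinates on pairs. So on $|\zeta|\le r$ there is a holomorphic $F(\zeta)\in SL(2,\mathbb C)$, close to $1$ and real for real $\zeta$, with $F\tilde{\mathcal M}F^{-1}=\mathcal M+O(\varepsilon)$.

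We may assume that $\varepsilon$ is small. Let $\im\zeta=\tau=\varepsilon^{1/5}$. The pair $\mathcal M$ satisfies ($*$), and therefore so does $F\tilde{\mathcal M}F^{-1}$. All four matrices thus contract the hyperbolic metric of the upper hemisphere by a factor $1-c\tau$, and corresponding maps differ by $O(\varepsilon/\tau)$ in that metric. The directions of $\Psi^-$ and $F\tilde\Psi^-$ are the limits of the compositions prescribed by $\sigma_n(\omega)$, so they differ by $O(\varepsilon/\tau^2)$. The same holds for $\Psi^+$. For unit states the denominator in (\ref{eq:G}) has modulus at least $c\tau$. Hence
$$G=F\tilde GF^t+O(\varepsilon/\tau^4)=F\tilde GF^t+O(\tau).$$

Both $G$ and $\tilde G$ are matrix Herglotz functions bounded at $ir$. So $\int_{-r}^r\|\tilde G(x+i\tau)\|dx\le C\log(1/\tau)$, and we may replace $F(x+i\tau)$ by $F(x)$ at a cost $O(\sqrt\tau)$ in $L^1$. For the same reason, if $f$ is Lipschitz and supported in $[-r/2,r/2]$, then $\pi^{-1}\int f(x)\im G(x+i\tau)dx$ differs by $O(\sqrt\tau\|f\|_{\rm Lip})$ from the integral of $f$ against the measure of $G$, and likewise for $\tilde G$.

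By (H3), points of $I$ and $\tilde I$ with the same future have rescaled positions within $C\theta^k$ of each other. By (H2), one uniformly Lipschitz cutoff therefore separates both cylinders from the rest of their rescaled spectra. We conclude that $\fm_I$ and $F\fm_{\tilde I}F^t$ agree on Lipschitz functions up to $O(\sqrt\tau\|f\|_{\rm Lip})$.

Finally, $d\mu_\omega=u_I^{-1}\tr(Y\,d\fm_I\,Y^t)$ on $I$, where $Y(x)$ is the transfer matrix from the left end of the block, in the frame $g_n$, to $0$. By (\ref{eq:gron}) and Proposition \ref{prop:ball}, $\|Y(x)\|^2\le Cu_I\mu_\omega(I)$ for complex $|x|\le r$. Take $Z=(YF)^t(YF)/(u_I\mu_\omega(I))$.
\end{proof}

\begin{proposition}\label{prop:salem}
The random measure $\mu_\omega$ is locally Salem of every exponent $s<D_\mu$, and $\nu$ is locally Salem of every exponent $s<D_\nu$. For every $s<D_\Sigma$, some nonzero measure on $\Sigma$ is locally Salem of exponent $s$.
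\end{proposition}

\begin{proof}
Fix $s<s'<D_\mu$. Partition $\Sigma$ into the maximal cylinders $I$ with $u_I\ge2^N/R$. They satisfy $u_I\asymp2^N/R$, and their levels lie between $cN$ and $CN$. Choose $k\asymp\log R$ so that the error in Lemma \ref{lem:model} is $O(1/R)$ for $|\xi|\le2^{N+1}$. Choose one representative $\tilde I$ of each $k$-type. There are at most $C\phi^k$ types of each level. For each of them put
$$B=\{x:\tr\fm_{\tilde I}([x-1/R,x+1/R])>R^{-s'}\}.$$
Let $\eta_I$ be the image of $1_B\tr(Z\,d\fm_{\tilde I})$ under $x\mapsto E_I+x/u_I$, and set
$$c_I=\mu_\omega(I),\qquad\rho_I=c_I^{-1}\mu_\omega|_I-\eta_I,\qquad\eta=\sum c_I\eta_I.$$

We first bound $\eta$. Let $x\in B$ be in the support of $\fm_{\tilde I}$. By (H2), the part of the support within $1/R$ of $x$ lies in a single sub-cylinder with $K\asymp R$. By (\ref{eq:sub}), its word satisfies $WK^{s'}\ge c$. So (\ref{eq:sub}), (\ref{eq:gibbs}) and Lemma \ref{lem:ld} give
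$$\EE\tr\fm_{\tilde I}(B)\le C\sum_{j\ge c\log R}\PP(W_jK_j^{s'}\ge c)\le CR^{-c}.$$
Using (\ref{eq:mean}) on each level, we get $\EE\|\eta\|\le CNR^{-c}\le CN^{-2}$.

Next we bound the Fourier transforms. Expanding $Z$ in its Taylor series in Lemma \ref{lem:model} gives $|\hat\rho_I(\xi)|^2\le C\Phi(\xi/u_I)+CR^{-2}$, where
$$\Phi(y)=\sum_{j\ge0}2^{-j}\Big\|\int_{\R\setminus B}e^{-iyx}(2x/r)^j\,d\fm_{\tilde I}(x)\Big\|^2.$$
The function $\Phi$ depends only on the type and on $\sigma_n(\omega)$. The measures appearing in it have bounded variation, and variation at most $CR^{-s'}$ on every interval of length $1/R$. By Plancherel's theorem, their Fourier transforms and the derivatives of these have squared $L^2$ norm at most $CR^{1-s'}$ on $[-CR,CR]$. Hence
\begin{equation}\label{eq:energy}
\sum_{l\in\Z,\ |l|\le CR}\ \sup_{[l,l+1]}\Phi\le CR^{1-s'}.
\end{equation}

Let $2^{N-1}\le|\xi|\le2^{N+1}$. Then $|\xi|/u_I\asymp R$, so the condition $\xi/u_I\in[l,l+1]$ confines $\log u_I$ to an interval of length $C/R$. Apply Proposition \ref{prop:spread} to the measure of maximal entropy. It shows that the sum of $\phi^{-n}$ over the cylinders of a given type of level $n$ which satisfy this condition is at most $C\phi^{-k}N/R$. Combining this with (\ref{eq:mean}) and (\ref{eq:energy}), and summing over types and levels,
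$$\EE\sum_Ic_I|\hat\rho_I(\xi)|^2\le CN^2R^{-s'}\le CR^{-s}.$$

For $\nu=\frac12\EE\mu_\omega$, multiply the formula of Lemma \ref{lem:model} by $\mu_\omega(I)$ and average. Given $b_n$, the position of the site $1$ is independent of $\sigma_n$. So we get the same formula for $\nu$, with a sum of two terms in which $\fm_{\tilde I}$ is replaced by its conditional means given $b_n$. By (\ref{eq:sub}) and Lemma \ref{lem:weights}(1), these give mass at most $C\phi^{-j}$ to sub-cylinders $j$ levels deeper. The argument above now applies, with Lemma \ref{lem:ld} for the measure of maximal entropy of $\mathcal A$, whose dimension is $D_\nu$.

Finally, by Bowen's formula $D_\Sigma$ is the dimension of a Gibbs measure on $\mathcal A$. Its Markov approximations have dimensions tending to $D_\Sigma$. So after refining the Markov partition there is a fully supported Markov measure of dimension greater than $s$. Its normalized restrictions to $I$ and $\tilde I$ are images of one measure on futures, under maps which after rescaling differ by $O(\theta^k)$. Thus it satisfies Lemma \ref{lem:model} with scalar measures and $Z=1$. The same argument applies, with Proposition \ref{prop:spread} and Lemma \ref{lem:ld} for this Markov measure.
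\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The pair $\delta_0,\delta_1$ is cyclic for $H_{\lambda,\omega}$, and $\mathbf H$ is the tensor sum of the $H_{\lambda_i,\omega_i}$. So the maximal spectral type of $\mathbf H$ is $\mu=\mu_{\lambda_1,\omega_1}*\dots*\mu_{\lambda_d,\omega_d}$. Write $D_i=D_\mu(\lambda_i)$. If $\sum D_i>1$, then $\mu$ is almost surely absolutely continuous by Propositions \ref{prop:crit} and \ref{prop:salem}.

Suppose that $\sum D_i\le1$. As $D_1>0$, the measure $\mu$ has no atoms. It is singular if its upper density is infinite $\mu$-almost everywhere, and for this it is enough that
\begin{equation}\label{eq:density}
\limsup_{\varepsilon\to0}\ \varepsilon^{-1}\prod_i\mu_{\lambda_i,\omega_i}([E_i-\varepsilon,E_i+\varepsilon])=\infty
\end{equation}
almost everywhere for the product measure. If $\sum D_i<1$, this follows from Theorem \ref{thm:dim}.

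Let $\sum D_i=1$, and let $\PP$ now denote the product of the $d$ measures (\ref{eq:gibbs}). For an integer $t\ge0$, stop the $i$-th sequence at the first $j$ with $K_j\ge e^t$, and put $V_i(t)=\log W_j+D_it$. Let $V=\sum V_i$. It has bounded increments, $V(t)/t\to0$ almost surely, and (\ref{eq:density}) says that $\sup V=\infty$. This event is invariant under shifting any one of the sequences, so by ergodicity it has probability $0$ or $1$. Assume that $\sup V<\infty$ almost surely.

For any stopping time $t$, Lemma \ref{lem:weights}(2) gives
\begin{equation}\label{eq:subadd}
V(t+t')\le V(t)+V'(t')+C,
\end{equation}
where $V'$ is computed from the remaining sequences. By (\ref{eq:gibbs}), their conditional law is at most $C\PP$. Stopping when $V$ first exceeds $a$, we get
$$\PP(\sup V>a+a'+C)\le C\,\PP(\sup V>a)\,\PP(\sup V>a').$$
So $\EE e^{\gamma\sup V}<\infty$ for some $\gamma\in(0,1]$.

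Since $D_i<D_\Sigma(\lambda_i)$, there are at least $ce^{(D_i+c)t}$ cylinders stopped at time $t$, and their total spectral measure is $2$. So for each $t$ some stopped words have $V(t)\le C-ct$. By mixing and Lemma \ref{lem:weights}(2), given any past, these words follow after a bounded gap with a probability bounded below in terms of $t$. They therefore occur almost surely, and (\ref{eq:subadd}) shows that $\inf V=-\infty$ almost surely.

Stopping when $V$ first drops below $-a$, and letting $a\to\infty$, we see from (\ref{eq:subadd}) that $V(t)\to-\infty$ in probability. By dominated convergence, $\EE e^{\gamma V(t)}\to0$. This sequence is submultiplicative up to a constant, so it decays exponentially. That contradicts $V(t)/t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dos}]
We have $\boldsymbol\nu=\nu_{\lambda_1}*\dots*\nu_{\lambda_d}$. If $\sum D_\nu(\lambda_i)>1$, it is absolutely continuous by Propositions \ref{prop:crit} and \ref{prop:salem}. Otherwise the proof of (\ref{eq:density}) applies, with $W_j=\phi^{-j}$ and the measure of maximal entropy of $\mathcal A$, because $D_\nu<D_\Sigma$.

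The spectrum of $\mathbf H$ is $\Sigma_{\lambda_1}+\dots+\Sigma_{\lambda_d}$. If $\sum D_\Sigma(\lambda_i)>1$, it carries a nonzero absolutely continuous measure, by the same two propositions. If $\sum D_\Sigma(\lambda_i)<1$, its box dimension is less than one.
\end{proof}

\section{An example}\label{sec:example}

We finish with the square Fibonacci Hamiltonian, $d=2$. The function $D_\nu$ is continuous and tends to $1$ as $\lambda\to0$ \cite{DG12,DGY}. All three dimensions tend to $0$ as $\lambda\to\infty$, since $D_\Sigma$ does \cite{DEGT}. One more limit is needed.

\begin{proposition}\label{prop:weak}
We have $D_\mu(\lambda)\to1$ as $\lambda\to0$.
\end{proposition}

\begin{proof}
Since $D_\mu=D_\nu h/\log\phi$, we must show that $h\to\log\phi$. In this proof $\lambda\le1$, and the constants $C,c$ are absolute. By (\ref{eq:suto}), the numbers of Lemma \ref{lem:frame} satisfy $s\le C\sqrt\lambda$ and $c\sqrt\lambda\le t\le C$. So in the frame $g_n$ the matrices $M_n$ and $M_{n-1}$ are within $C\sqrt\lambda$ of rotations, $\|M_nM_{n-1}-M_{n-1}M_n\|\le C\lambda$, and (\ref{eq:three}) holds with an absolute constant.

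Fix a large $\ell$, and let $\lambda$ be small in terms of $\ell$. An $(n+\ell)$-block is a string of $q\asymp\phi^\ell$ blocks of level $n$, whose types follow the word $v_0(1)\cdots v_0(q)$. Given a real solution, let $\Psi^i$ be its state at the left end of the $i$-th of them, and $e_i$ its mass there. By (\ref{eq:three}), the total mass $e=\sum e_i$ is at least $c\lambda\|Q_n\||\Psi^1|^2$.

Fix $i$. By equidistribution there are at least $cq$ integers $j$, positive or negative, such that $1\le i+2j\le q$, $\operatorname{dist}(j\alpha,\Z)\le1/20$, and $i\alpha$, $(i+j)\alpha$, $(i+2j)\alpha$ lie modulo $1$ in the same one of the intervals $[0,1-\alpha)$ and $[1-\alpha,1)$. The blocks $i$, $i+j$, $i+2j$ then have the same type, and the two stretches between their left ends contain equally many blocks of each type.

The transfer matrices across the two stretches are thus products of the same factors, in possibly different orders. They have norm at most $2$ and differ by $O_\ell(\lambda)$. If $A$ is the first of them, the Cayley--Hamilton theorem gives
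$$\Psi^i=(\tr A)\Psi^{i+j}-\Psi^{i+2j}+O_\ell(\lambda|\Psi^1|).$$
Therefore $e_i\le C(e_{i+j}+e_{i+2j})+O_\ell(\lambda)e$. Averaging over $j$ gives $e_i\le Ce/q$ for small $\lambda$, that is, $W_{n,\ell}\le C\phi^{-\ell}$. By submultiplicativity, $h\ge\log\phi-\ell^{-1}\log C$.
\end{proof}

Now fix any $\lambda_1>0$, however large, and let $\lambda_2$ vary. Each of the following four regimes contains a nonempty open set of values of $\lambda_2$.
\begin{enumerate}
\item If $\lambda_2$ is small, then $D_\mu(\lambda_1)+D_\mu(\lambda_2)>1$, and the spectrum is almost surely purely absolutely continuous.
\item If $1-D_\nu(\lambda_1)<D_\nu(\lambda_2)<1-D_\mu(\lambda_1)$, then the spectrum is almost surely purely singular continuous, but the density of states is absolutely continuous.
\item If $1-D_\Sigma(\lambda_1)<D_\nu(\lambda_2)<1-D_\nu(\lambda_1)$, then the density of states is singular, but the spectrum has positive Lebesgue measure. For almost every pair this regime was found in \cite{DG18}.
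\item If $\lambda_2$ is large, then the spectrum has Lebesgue measure zero.
\end{enumerate}
In the first two regimes the measure in Shubin's formula (\ref{eq:shubin}) has a density, while the spectral types of the operators are opposite.

\begin{thebibliography}{DEGT08}
\bibitem[ARW21]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Pointwise normality and Fourier decay for self-conformal measures}, Adv. Math. \textbf{393} (2021), 108096.
\bibitem[Can09]{Can} S. Cantat, \emph{Bers and H\'enon, Painlev\'e and Schr\"odinger}, Duke Math. J. \textbf{149} (2009), 411--460.
\bibitem[Cas86]{Cas} M. Casdagli, \emph{Symbolic dynamics for the renormalization map of a quasiperiodic Schr\"odinger equation}, Comm. Math. Phys. \textbf{107} (1986), 295--318.
\bibitem[Che98]{Che} N. Chernov, \emph{Markov approximations and decay of correlations for Anosov flows}, Ann. of Math. \textbf{147} (1998), 269--324.
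\bibitem[DEG15]{DEG} D. Damanik, M. Embree and A. Gorodetski, \emph{Spectral properties of Schr\"odinger operators arising in the study of quasicrystals}, Mathematics of aperiodic order, Progr. Math. 309, Birkh\"auser, 2015.
\bibitem[DEGT08]{DEGT} D. Damanik, M. Embree, A. Gorodetski and S. Tcheremchantsev, \emph{The fractal dimension of the spectrum of the Fibonacci Hamiltonian}, Comm. Math. Phys. \textbf{280} (2008), 499--516.
\bibitem[DG09]{DG09} D. Damanik and A. Gorodetski, \emph{Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian}, Nonlinearity \textbf{22} (2009), 123--143.
\bibitem[DG12]{DG12} D. Damanik and A. Gorodetski, \emph{The density of states measure of the weakly coupled Fibonacci Hamiltonian}, Geom. Funct. Anal. \textbf{22} (2012), 976--989.
\bibitem[DG18]{DG18} D. Damanik and A. Gorodetski, \emph{Spectral transitions for the square Fibonacci Hamiltonian}, J. Spectr. Theory \textbf{8} (2018), 1487--1507.
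\bibitem[DGS15]{DGS} D. Damanik, A. Gorodetski and B. Solomyak, \emph{Absolutely continuous convolutions of singular measures and an application to the square Fibonacci Hamiltonian}, Duke Math. J. \textbf{164} (2015), 1603--1640.
\bibitem[DGY16]{DGY} D. Damanik, A. Gorodetski and W. Yessen, \emph{The Fibonacci Hamiltonian}, Invent. Math. \textbf{206} (2016), 629--692.
\bibitem[DL99]{DL} D. Damanik and D. Lenz, \emph{Uniform spectral properties of one-dimensional quasicrystals, I. Absence of eigenvalues}, Comm. Math. Phys. \textbf{207} (1999), 687--696.
\bibitem[Dol98]{Dol} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998), 357--390.
\bibitem[Fen11]{Fen} D.-J. Feng, \emph{Equilibrium states for factor maps between subshifts}, Adv. Math. \textbf{226} (2011), 2470--2502.
\bibitem[Gol09]{Gol} W. Goldman, \emph{Trace coordinates on Fricke spaces of some simple hyperbolic surfaces}, Handbook of Teichm\"uller theory, Vol. II, Eur. Math. Soc., 2009.
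\bibitem[HS12]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012), 1001--1059.
\bibitem[JL00]{JL} S. Jitomirskaya and Y. Last, \emph{Power law subordinacy and singular spectra. II. Line operators}, Comm. Math. Phys. \textbf{211} (2000), 643--658.
\bibitem[Kau80]{Kau} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika \textbf{27} (1980), 262--267.
\bibitem[KST87]{KST} M. Kohmoto, B. Sutherland and C. Tang, \emph{Critical wave functions and a Cantor-set spectrum of a one-dimensional quasicrystal model}, Phys. Rev. B \textbf{35} (1987), 1020--1033.
\bibitem[Lec25]{Lec} G. Leclerc, \emph{Fourier decay of equilibrium states and the Fibonacci Hamiltonian}, arXiv:2507.23731.
\bibitem[Mos56]{Mos} J. Moser, \emph{The analytic invariants of an area-preserving mapping near a hyperbolic fixed point}, Comm. Pure Appl. Math. \textbf{9} (1956), 673--692.
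\bibitem[MY01]{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001), 45--96.
\bibitem[PT93]{PT} J. Palis and F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.
\bibitem[ST16]{ST} S. Schmieding and R. Trevi\~no, \emph{Traces of random operators associated with self-affine Delone sets and Shubin's formula}, arXiv:1610.10030.
\bibitem[Sut87]{Su87} A. S\"ut\H{o}, \emph{The spectrum of a quasiperiodic Schr\"odinger operator}, Comm. Math. Phys. \textbf{111} (1987), 409--415.
\bibitem[Sut89]{Su89} A. S\"ut\H{o}, \emph{Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian}, J. Stat. Phys. \textbf{56} (1989), 525--531.
\bibitem[TZ23]{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. \textbf{197} (2023), 65--158.
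\end{thebibliography}

\end{document}
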